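\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Law}{Law}

\title{Temperature Chaos for the Continuum Directed Polymer\\ at any two Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the free energies of the continuum directed random polymer at any two distinct temperatures, computed in the same white noise, converge to independent directed landscapes. The two polymers converge to independent geodesics. Ganguly, Ginsburg and Himwich \cite{GGH} obtained this decoupling of the free energies when the ratio of the temperatures diverges. Our proof adapts an argument of Flath \cite{Flath} for branching Brownian motion: optimisers that use disjoint parts of the noise are negatively correlated, and the two optimisers rarely meet. It applies to any two associated local models whose limiting landscapes have different transversal scales.
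\end{abstract}

\section{Introduction and results}

The continuum directed random polymer is a Brownian path reweighted by the white noise that it collects. Its free energy solves the Kardar--Parisi--Zhang (KPZ) equation, and it is a standard test case for the low-temperature theory of disordered systems. In a given environment the polymer follows a narrow corridor, selected by a balance between energy and entropy. \emph{Temperature chaos} is the prediction that any change of temperature, with the environment kept fixed, selects on large scales an unrelated corridor with an unrelated free energy.

To define the model, let $\xi$ be a white noise on $\R^2$ and let $\beta>0$ be the inverse temperature. The partition function $Z_\beta(x,s;y,t)$ is the It\^o solution of
\[
\partial_tZ_\beta=\tfrac12\partial_y^2Z_\beta+\beta\xi Z_\beta,\qquad Z_\beta(x,s;\cdot,s)=\delta_x .
\]
It has a positive continuous version on $\R^4_\uparrow=\{(x,s;y,t):s<t\}$ \cite{AJRS}. Given $\xi$, the polymer from $(x_0,t_0)$ to $(x_{n+1},t_{n+1})$ is the continuous path whose positions at times $t_1<\dots<t_n$ have density proportional to $\prod_{k=0}^{n}Z_\beta(x_k,t_k;x_{k+1},t_{k+1})$ \cite{AKQ}. For $T>0$, set
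\[
H_{\beta,T}(x,s;y,t):=\frac{\log Z_\beta(\rho_{\beta,T}\,x,Ts;\rho_{\beta,T}\,y,Tt)+\beta^4T(t-s)/24}{\chi_{\beta,T}},
\]
where $\rho_{\beta,T}:=(2\beta^2T^2)^{1/3}$ and $\chi_{\beta,T}:=(\beta^4T/2)^{1/3}$.

At a single temperature the large-scale behaviour is understood. Wu \cite{Wu} proved that
\begin{equation}\label{eq:wu}
H_{\beta,T}\xrightarrow[T\to\infty]{d}\cL
\end{equation}
for the topology of locally uniform convergence on $\R^4_\uparrow$. Here $\cL$ is the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. Das and Zhu \cite{DZ} proved that the annealed laws of the rescaled polymer paths are tight.

For two temperatures, Fisher and Huse \cite{FH} predicted chaos however small $\beta_1-\beta_2\neq0$ may be; see also \cite{SY,dSB}. Ganguly, Ginsburg and Himwich \cite{GGH} proved that the two free energies decouple when $T=1$ and $1\ll\beta_1\ll\beta_2$. By scaling, two fixed temperatures and $T\to\infty$ correspond to a \emph{fixed} ratio $\beta_2/\beta_1$. Our main result settles this case.

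\begin{theorem}[Temperature chaos for the free energy]\label{thm:energy}
For any two distinct $\beta_1,\beta_2>0$,
\[
(H_{\beta_1,T},H_{\beta_2,T})\xrightarrow[T\to\infty]{d}(\cL,\cL'),
\]
where $\cL$ and $\cL'$ are independent directed landscapes.
\end{theorem}

The paths decouple as well, and their overlap vanishes.

\begin{theorem}[Temperature chaos for the paths]\label{thm:paths}
Let $\beta_1\ne\beta_2$. Given $\xi$, let $X_1,X_2$ be independent polymers from $(0,0)$ to $(0,T)$ at inverse temperatures $\beta_1,\beta_2$. Under the annealed law, $(X_i(T\,\cdot)/\rho_{\beta_i,T})_{i=1,2}$ converges in $C([0,1])^2$ to two independent copies of the geodesic of $\cL$ from $(0,0)$ to $(0,1)$. In particular,
\[
\lim_{\delta\to0}\limsup_{T\to\infty}\frac1T\int_0^T\P\bigl(|X_1(t)-X_2(t)|\le\delta T^{2/3}\bigr)\,dt=0 .
\]
\end{theorem}

Both theorems follow from a statement that does not refer to polymers. A \emph{directed landscape of speed} $\lambda>0$ is a process distributed as
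\begin{equation}\label{eq:speed}
\cL(x,\lambda s;y,\lambda t)\overset{d}{=}\lambda^{1/3}\cL(\lambda^{-2/3}x,s;\lambda^{-2/3}y,t).
\end{equation}
A family of random variables is \emph{associated} if any two bounded increasing functions of finitely many of them have non-negative covariance.

\begin{definition}[Local sequence]\label{def:local}
A sequence $L^N$ of random continuous functions on $\R^4_\uparrow$ is \emph{local} with respect to white noises $\xi^N$ if there is a function $\varphi$, decaying faster than any power, with the following property. For every $u=(x,s;y,t)$ and $w>0$ there are variables $Y^N$, measurable with respect to $\xi^N$ on $[x\wedge y-w,x\vee y+w]\times[s,t]$, such that
\[
\limsup_{N\to\infty}\P\bigl(|L^N(u)-Y^N|>\delta\bigr)\le\varphi\bigl(w(t-s)^{-2/3}\bigr)\qquad\text{for all }\delta>0 .
\]
\end{definition}

\begin{theorem}[Landscapes of different speeds decouple]\label{thm:general}
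Let $L_1^N$ and $L_2^N$ be local with respect to the same noises, and suppose that $\{L_i^N(u):i=1,2,\ u\in\R^4_\uparrow\}$ is associated for each $N$. Suppose that $L_i^N$ converges in law to a directed landscape of speed $\lambda_i$, with $\lambda_1\ne\lambda_2$. Then $(L^N_1,L^N_2)$ converges in law, and the two limits are independent.
\end{theorem}

We follow the scheme of Flath's proof \cite{Flath} of the ergodic theorem for the maximum of branching Brownian motion. He uses the van den Berg--Kesten--Reimer (BKR) inequality to bound the covariance of two extremal events by the probability that the two optimisers lie in the same subtree. He then shows that this probability is small.

Here the optimisers are geodesics, and the subtrees are replaced by spatial windows in each of $K$ thin time strips. The first step bounds the covariance by about $K^{1/3}$ times a meeting probability (Proposition~\ref{prop:cov}). For two identical landscapes this probability is about $K^{-1/3}$, so the second step must use the difference of speeds to gain a power of $K$ (Theorem~\ref{thm:sep}). The gain comes from rare spikes. The two landscapes have the same local Brownian behaviour, but a spike of a given probability is taller in the faster one.

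\section{Proof of Theorem~\ref{thm:general}}\label{sec:main}

This section proves Theorem~\ref{thm:general} from a series of lemmas, which are themselves proved in Section~\ref{sec:lemmas}. The facts that we quote about the directed landscape and Brownian motion are stated in Section~\ref{sec:tools}.

After relabelling and a linear change of time, we may assume that $\lambda_1=1$ and $\lambda_2=\lambda<1$. The pairs $(L_1^N,L_2^N)$ are tight. We call any subsequential limit $(L_1,L_2)$ of such a sequence an \emph{admissible pair}, and we must show that its components are independent. The hypotheses, and therefore the class of admissible pairs, are preserved by the rescalings
\begin{equation}\label{eq:rescale}
L\longmapsto\tau^{-1/3}L(z+\tau^{2/3}x,\,t_0+\tau s;\,z+\tau^{2/3}y,\,t_0+\tau t).
\end{equation}

The white noise does not survive in the limit, so we first say what information a window carries.

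\begin{definition}[Window $\sigma$-fields]
Fix a strip $\R\times[s,t]$. For a compact interval $U'$, let $\mathcal D_k(U')$ be the set of $(x,s';y,t')$ such that $x,y\in U'\cap16^{-k}\Z$ and $[s',t']$ is one of the $2^k$ equal subintervals of $[s,t]$. For an open interval $U$, possibly unbounded, set
\[
\cF_U:=\bigvee_{U'\subset U}\ \bigcap_{n\ge1}\sigma\bigl(L_i(u):i=1,2,\ u\in\mathcal D_k(U'),\ k\ge n\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:restricted}
For $x,y\in U$ there is an $\cF_U$-measurable function $L_i^U(x,y)$ of $L_i$ such that almost surely $L_i^U(x,y)\le L_i(x,s;y,t)$, with equality if a geodesic of $L_i$ from $(x,s)$ to $(y,t)$ stays in $U$.
\end{lemma}

Part (iv) of the next lemma is Flath's inequality for cross-index unions \cite{Flath}, with overlapping windows in place of subtrees.

\begin{lemma}[BKR inequality for windows]\label{lem:bkr}
An admissible pair has the following properties.
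\begin{enumerate}
\item[(i)] The family $\{L_i(u)\}$ is associated.
\item[(ii)] Its restrictions to time intervals with disjoint interiors are independent.
\item[(iii)] In any strip, the $\sigma$-fields $\cF_U$ of disjoint open intervals are mutually independent.
\item[(iv)] In any strip, for finitely many open intervals $U_k$ and events $A_k,E_k\in\cF_{U_k}$,
\[
\P\Bigl(\bigcup_{k,l:\,U_k\cap U_l=\emptyset}A_k\cap E_l\Bigr)\le\P\Bigl(\bigcup_kA_k\Bigr)\,\P\Bigl(\bigcup_lE_l\Bigr).
\]
\end{enumerate}
\end{lemma}

Fix endpoints $\mathsf x_i,\mathsf y_i\in\R$. Let $V_i:=L_i(\mathsf x_i,0;\mathsf y_i,1)$, and let $\pi_i$ be the corresponding geodesic. We write $\P_s$ for the law under which $L_2$ is replaced after time $s$ by an independent copy, the two parts being joined by metric composition. Under $\P_s$ the two landscapes keep their marginal laws and their joint past, but have independent futures.

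Let $\alpha\in(0,10^{-3}]$ and let $K$ be a large integer. Set
\[
w:=K^{\alpha-2/3},\qquad
m_K:=\sup_{K^{-\alpha}\le s\le1-K^{-\alpha}}\P_s\bigl(|\pi_1(s)-\pi_2(s)|\le3w\bigr).
\]
Constants $C,c$ depend only on $\lambda$, while $C'$ may also depend on $\alpha$ and the endpoints. A quantity is \emph{negligible} if it is $O(K^{-n})$ for every $n$, uniformly in the times and positions considered.

\begin{proposition}\label{prop:cov}
As $K\to\infty$, we have $\Cov(V_1,V_2)\le4K^{1/3+2\alpha}m_K+o(1)$.
\end{proposition}

\begin{theorem}[Separation of the optimisers]\label{thm:sep}
There is $\alpha\in(0,10^{-3}]$, depending only on $\lambda$, such that $m_K\le K^{-1/3-3\alpha}$ for all large $K$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Letting $K\to\infty$ in these two results gives $\Cov(V_1,V_2)\le0$. By association the covariance is zero, for all endpoints.

We conclude as in Newman \cite{Newman}. Let $X$ and $Y$ be finite vectors of values of $L_1(\cdot,0;\cdot,1)$ and $L_2(\cdot,0;\cdot,1)$, and let $f,g$ be $1$-Lipschitz in each coordinate. The functions $\sum X_k\pm f(X)$ and $\sum Y_l\pm g(Y)$ are increasing, so
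\[
|\Cov(f(X),g(Y))|\le\sum_{k,l}\Cov(X_k,Y_l)=0 .
\]
By \eqref{eq:rescale}, the \emph{sheets} $L_1(\cdot,s;\cdot,t)$ and $L_2(\cdot,s;\cdot,t)$ are thus independent for all $s<t$. By Lemma~\ref{lem:bkr}(ii), the $2n$ sheets of any $n$ consecutive time intervals are mutually independent. Metric composition then shows that $L_1$ and $L_2$ are independent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
Let $\widetilde L_i$ be obtained by resampling $L_i$ on an interval $[s',s]\subset[0,1]$ of length $\tau$, and let $\widetilde V_i$ be the new passage time. With $u=(\pi_i(s'),s';\pi_i(s),s)$ we have $V_i-\widetilde V_i\le L_i(u)-\widetilde L_i(u)$, and the parabolic terms cancel in this difference. By Lemma~\ref{lem:dov}(ii), (iv) and symmetry, for every $n$,
\begin{equation}\label{eq:resample}
\|V_i-\widetilde V_i\|_n=O\bigl(\tau^{1/3}\log^2(2/\tau)\bigr).
\end{equation}

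Cut $[0,1]$ into two end intervals of length $\lceil K^{1-\alpha}\rceil/K$ and at most $K$ middle intervals of length $1/K$. For each interval, let $\Delta_i$ be the increment of the Doob martingale of $V_i$ in the time filtration of the pair. Then $\Cov(V_1,V_2)$ is the sum of the terms $\E[\Delta_1\Delta_2]$. By Jensen's inequality and \eqref{eq:resample}, the end intervals contribute $o(1)$.

Let $[s',s]$ be a middle interval. Write
\[
V_i=\max_{x,y}\bigl(f_i(x)+L_i(x,s';y,s)+\hat f_i(y)\bigr),\qquad f_i=L_i(\mathsf x_i,0;\cdot,s'),\quad \hat f_i=L_i(\cdot,s;\mathsf y_i,1).
\]
Let $\mathcal O=\sigma(f_1,f_2,\hat f_1,\hat f_2)$, which is independent of the strip $\R\times[s',s]$. The increment $\Delta_i$ is obtained by integrating out $\hat f_i$ and centring with respect to the strip. By bilinearity,
\begin{equation}\label{eq:bilinear}
\E[\Delta_1\Delta_2]=\E_s\bigl[\Cov(V_1,V_2\mid\mathcal O)\bigr].
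\end{equation}

We work under $\P_s$. In the strip, take the windows $U_k=((k-1)w,(k+1)w)$ for $|k|\le K$, and set
\[
V_i^k:=\sup_{x,y\in\mathbb Q\cap U_k}\bigl(f_i(x)+L_i^{U_k}(x,y)+\hat f_i(y)\bigr)\le V_i .
\]
Let $G$ be the event that, for $i=1,2$, we have $|\pi_i(s)|\le K^\alpha$ and $|\pi_i(s)-\pi_i(s')|\le w/8$, and the variable $\Xi$ of Lemma~\ref{lem:dov} for the rescaled strip is at most $K^{\alpha/2}$. Then $\P_s(G^c)$ is negligible.

On $G$, choose $k_i$ with $|\pi_i(s)-k_iw|\le w/2$. By Lemma~\ref{lem:confine}, every geodesic across the strip with both ends within $3w/4$ of $k_iw$ stays in $U_{k_i}$. Hence $V_i=V_i^{k_i}$. If moreover $|\pi_1(s)-\pi_2(s)|>3w$, then $U_{k_1}$ and $U_{k_2}$ are disjoint. Condition on $\mathcal O$ and apply Lemma~\ref{lem:bkr}(iv) to $A_k=\{V_1^k>v_1\}$ and $E_k=\{V_2^k>v_2\}$. This gives, for all $v_1,v_2$,
\begin{equation}\label{eq:negcor}
\Cov\bigl(\mathbf 1\{V_1>v_1\},\mathbf 1\{V_2>v_2\}\mid\mathcal O\bigr)\le\P_s\bigl(G^c\cup\{|\pi_1(s)-\pi_2(s)|\le3w\}\mid\mathcal O\bigr).
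\end{equation}

Finally, let $M=K^{\alpha-1/3}$. By \eqref{eq:resample} with $n$ large, truncating $V_i-\E_s[V_i\mid\mathcal O]$ at $\pm M$ changes \eqref{eq:bilinear} by a negligible amount. The conditional covariance of the truncated variables is the integral of the left side of \eqref{eq:negcor} over a square of side $2M$. So each middle interval contributes at most $4M^2m_K$ plus a negligible term, and we sum over the intervals.
\end{proof}

It remains to prove Theorem~\ref{thm:sep}. Fix $s\in[K^{-\alpha},1-K^{-\alpha}]$ and $|z|\le K^\alpha$, and set
\[
\ell:=K^{-5\alpha},\qquad\eta:=K^{2\alpha-1/3}.
\]
For $|y|\le\ell$, define the past and future profiles
\[
h_i(y):=L_i(\mathsf x_i,0;z+y,s)-L_i(\mathsf x_i,0;z,s),\qquad
g_i(y):=L_i(z+y,s;\mathsf y_i,1)-L_i(z,s;\mathsf y_i,1).
\]
From now on $B$ is a two-sided Brownian motion of variance $2$ with $B(0)=0$.

\begin{lemma}\label{lem:compare}
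Let $f$ be one of $h_1,h_2,g_1,g_2$. For large $K$ and every Borel set $A\subset C([-\ell,\ell])$, we have $\P(f\in A)\le C'\,\P(B\in A)^{1-\alpha}$.
\end{lemma}

If $\pi_i(s)$ is close to $z$, then $-g_i$ must stay above the wall $h_i-\eta$. We therefore define, for a deterministic function $h$,
\[
F(h):=\P\bigl(B(y)\ge h(y)-\eta\ \text{ for all }|y|\le\ell\bigr).
\]
The difference of speeds enters only through the following improvement of the Cauchy--Schwarz inequality.

\begin{proposition}\label{prop:walls}
There is $c_*\in(0,1]$, depending only on $\lambda$, such that for every $\alpha\in(0,10^{-3}]$ and all large $K$, uniformly in $s$ and $z$,
\[
\E[F(h_1)F(h_2)]\le CK^{-c_*}\|F(h_1)\|_2\,\|F(h_2)\|_2+C'K^{-10}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Suppose that $|\pi_1(s)-\pi_2(s)|\le3w$. Outside an event of negligible probability, both points are within $4w$ of some $z\in w\Z\cap[-K^\alpha,K^\alpha]$. There are at most $3K^{2/3}$ such $z$. By Lemma~\ref{lem:compare}, we may also assume that $|h_i|,|g_i|\le\eta/2$ on $[-4w,4w]$ for all of them. Since $\pi_i(s)$ is a maximiser, $h_i+g_i\le\eta$ on $[-\ell,\ell]$ for $i=1,2$.

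Under $\P_s$, the three objects $(h_1,h_2)$, $g_1$ and $g_2$ are independent. By Lemma~\ref{lem:compare} and Jensen's inequality, for a given $z$ the last event has probability at most $C'\,\E[F(h_1)F(h_2)]^{1-\alpha}$. Next, $\E[F(h_i)^2]$ is the probability that two independent copies of $B$ both stay above $h_i-\eta$. Lemmas~\ref{lem:compare} and~\ref{lem:wedge} give
\[
\E[F(h_i)^2]\le C'(\eta^2/\ell)^{\frac32(1-\alpha)}\le C'K^{-1+15\alpha}.
\]
By Proposition~\ref{prop:walls}, $m_K\le C'K^{2/3}K^{-1-c_*+17\alpha}$. It suffices to take $\alpha=\min(c_*/21,10^{-3})$.
\end{proof}

To prove Proposition~\ref{prop:walls}, we split the past into dyadic strips and place a two-state switch in some of them. Turning a switch on creates a spike in the wall $h_1$, and at worst a lower spike in $h_2$. We need five lemmas.

Let $\kappa_i:=\lambda_i^{1/3}$, so that $\kappa_2<\kappa_1=1$. Fix $\eps=\eps(\lambda)\in(0,1/20)$ such that
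\begin{equation}\label{eq:eps}
(1-2\eps)(1-7\eps)^2>(\kappa_2+5\eps)^2+9\eps^2 .
\end{equation}
Let $D$ be a large constant depending only on $\lambda$, and set
\[
R:=D^{3/2},\qquad a:=D/\sqrt R=D^{1/4},\qquad b:=\lceil\log^2D\rceil .
\]
The \emph{roughness} of a pair of sheets $\sS=(S_1,S_2)$ across a strip of height $\tau$ is
\[
\zeta(\sS):=1+\max_{i=1,2}\ \sup_{x,y\in\R}\frac{|S_i(x,y)+(x-y)^2/(\lambda_i\tau)|}{\tau^{1/3}\log^2\bigl(2+(|x|+|y|)\tau^{-2/3}\bigr)} .
\]
For the sheets of an admissible pair, Lemma~\ref{lem:dov}(ii) gives $\P(\zeta>m)\le Ce^{-cm}$.

\begin{lemma}[Switch]\label{lem:switch}
Let $P$ be the law of $(L_i(\cdot,0;\cdot,1))_{i=1,2}$ for an admissible pair. For $D\ge D_0(\lambda)$ there are $p=p(D,\lambda)\in(0,1/2)$ and random pairs of sheets $\sS^-,\sS^+$ such that
\[
P=(1-p)\Law(\sS^-)+p\Law(\sS^+).
\]
There is an event of probability at least $1-2e^{-D}$, on which we call the switch \emph{active}, such that $\sS^+=\sS^-$ outside it, and on it, for $i=1,2$:
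\begin{enumerate}
\item[(a)] $S_i^+(x,y)=S_i^-(x,y)$ if $x,y\le(1-\eps)R$, and also if $x,y\ge(1+\eps)R$;
\item[(b)] $S_1^+(R,R)\ge D$;
\item[(c)] $S_i^+(x,y)+(x-y)^2/\lambda_i\le(\kappa_i+\eps)D$ if $|x|,|y|\le2R$;
\item[(d)] $\zeta(\sS^+)\le D^{6/5}$.
\end{enumerate}
\end{lemma}

Let $J:=\lfloor\frac12\log_2K\rfloor$. For $0\le j\le J$ set
\[
\tau_j:=2^{-j-1}s,\qquad r_j:=\tau_j^{2/3},\qquad R_j:=Rr_j,
\]
so that $D\tau_j^{1/3}=a\sqrt{R_j}$. Cut $[0,s]$ into consecutive strips numbered $0,\dots,J$, of heights $\tau_0,\dots,\tau_{J-1},2\tau_J$. We measure positions from $z$, and write $\sS_j=(S_{1,j},S_{2,j})$ for the sheets of strip $j$. By metric composition, $h_i(y)=W_i(y)-W_i(0)$, where
\begin{equation}\label{eq:chain}
W_i(y):=\max\Bigl\{\sum_{j=0}^JS_{i,j}(x_j,x_{j+1}):\ x_0=\mathsf x_i-z,\ x_{J+1}=y\Bigr\}.
\end{equation}
This formula makes sense for any continuous sheets of finite roughness. We call a maximiser an \emph{optimal chain} to $y$. Given numbers $\zeta_0,\dots,\zeta_J$, we say that an index $j$ is \emph{$A$-tame} for them if $\zeta_k\le A\cdot1.01^{|k-j|}$ for all $k$.

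\begin{lemma}[Localisation of optimal chains]\label{lem:chain}
Let $K$ be large, and let $j\in[J/2,J)$ be $A$-tame for $(\zeta(\sS_k))_k$. For $|y|\le\ell$, every optimal chain to $y$ satisfies
\[
|x_k-y|\le CA\,r_j\log^2(e+|y|/r_j),\qquad j-1\le k\le j+2 .
\]
\end{lemma}

\begin{lemma}\label{lem:count}
Let $\zeta_0,\dots,\zeta_J$ be independent, with $\P(\zeta_k>m)\le Ce^{-cm}$. If $D$ is large in terms of $C$ and $c$, then with probability at least $1-2^{-100J}$ all but at most $J/(20b)$ indices are $D^{1/8}$-tame.
\end{lemma}

\begin{lemma}[Cost of a spike]\label{lem:spike}
For large $D$ there are $0<q_1<q_2$, depending only on $D$ and $\lambda$, with the following property. Let $\ell'\ge2$, and let $\psi^-,\psi^+$ be continuous functions on $[0,\ell']$ that agree outside $I:=(1-2\eps,1+2\eps)$. Suppose that $\psi^-(0)<0$ and $\psi^-(y)\le\eps a(1+y)$ for all $y$. Let
\[
Q:=\frac{\P(B\ge\psi^+\text{ on }[0,\ell'])}{\P(B\ge\psi^-\text{ on }[0,\ell'])}.
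\]
If $\psi^+(1)\ge(1-4\eps)a$, then $Q\le q_1$. If $\psi^+\le(\kappa_2+5\eps)a$ on $I$, then $Q\ge q_2$.
\end{lemma}

\begin{lemma}\label{lem:cube}
Let $f_1,f_2$ be positive functions on $\{0,1\}^n$, and let $0<q_1<q_2$. Suppose that changing any coordinate from $0$ to $1$ multiplies $f_1$ by at most $q_1$ and $f_2$ by at least $q_2$. Then, under the product Bernoulli$(p)$ measure, $\E[f_1f_2]\le2e^{-\gamma n}\|f_1\|_2\|f_2\|_2$, where $\gamma=\gamma(p,q_1,q_2)>0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:walls}]
Let $\mathcal J$ be the set of multiples of $b$ in $[J/2,J)$. The pairs $\sS_j$ are independent, so we may construct them as follows. For $j\in\mathcal J$, take independent switches $(\sS_j^-,\sS_j^+)$, obtained from Lemma~\ref{lem:switch} through \eqref{eq:rescale}, and independent Bernoulli$(p)$ variables $\sigma_j$. Set $\sS_j=\sS_j^+$ if $\sigma_j=1$ and $\sS_j=\sS_j^-$ otherwise. For $j\notin\mathcal J$, write $\sS_j^-=\sS_j$.

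Let $\cP_1$ be the set of $j\in\mathcal J$ that are active and $D^{1/8}$-tame for $(\zeta(\sS_k^-))_k$. It does not depend on $\sigma$. The law of $\sS_k^-$ is at most twice that of $\sS_k$, so Lemma~\ref{lem:count} applies. Also, the probability that more than $J/(20b)$ switches are inactive is at most $2^J(2e^{-D})^{J/(20b)}\le2^{-100J}$. Hence
\begin{equation}\label{eq:P1}
\P\bigl(|\mathcal J\setminus\cP_1|>J/(10b)\bigr)\le2\cdot2^{-100J}.
\end{equation}
For large $K$ we have $R_0\ge\ell$, and $\eta^2\le R_j\le\ell/2$ for $j\in\mathcal J$. The intervals
\[
I_j:=\bigl((1-2\eps)R_j,(1+2\eps)R_j\bigr),\qquad j\in\mathcal J,
\]
are disjoint.

\medskip
\noindent\textbf{Effect of one switch on the walls.}
Fix $j\in\cP_1$ and arbitrary states of the other switches. Let $W_i^-,h_i^-$ correspond to $\sigma_j=0$, and $W_i^+,h_i^+$ to $\sigma_j=1$. We claim that
\begin{align}
h_i^+&=h_i^-\quad\text{on }[-\ell,\ell]\setminus I_j,\label{eq:off}\\
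h_i^+&\le h_i^-+(\kappa_i+2\eps)a\sqrt{R_j}\quad\text{on }I_j,\label{eq:up}\\
h_1^+(R_j)&\ge h_1^-(R_j)+(1-\eps)a\sqrt{R_j}.\label{eq:low}
\end{align}

By (d), the index $j$ is $D^{6/5}$-tame in both configurations. For large $D$, the quantity $CD^{6/5}\log^2(e+|v|)$ is at most $\eps R$ if $|v|\le2R$, and at most $|v|/4$ otherwise. Let $y\notin I_j$. By Lemma~\ref{lem:chain}, an optimal chain to $y$ in either configuration has $x_j,x_{j+1}$ both at most $(1-\eps)R_j$ or both at least $(1+\eps)R_j$. By (a), it has the same weight in the other configuration. So $W_i^+(y)=W_i^-(y)$. This includes $y=0$, and \eqref{eq:off} follows.

For $y\in I_j$, an optimal chain for $W_i^+(y)$ has $|x_j|,|x_{j+1}|\le2R_j$. By (c) and $\zeta(\sS_j^-)\le D^{1/8}$,
\[
W_i^+(y)-W_i^-(y)\le(S_{i,j}^+-S_{i,j}^-)(x_j,x_{j+1})\le\bigl((\kappa_i+\eps)D+D^{1/8}\log^2(2+4R)\bigr)\tau_j^{1/3}.
\]
This gives \eqref{eq:up}.

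When $\sigma_j=0$, the index $j$ is even $D^{1/8}$-tame, because the other switches are at distance at least $b$ and $1.01^b\ge D^{6/5}$. So an optimal chain for $W_1^-(R_j)$ has $x_{j-1},\dots,x_{j+2}$ within $D^{1/4}r_j$ of $R_j$. Move $x_j$ and $x_{j+1}$ to $R_j$, and turn the switch on. The three old weights in strips $j-1,j,j+1$ and the two new weights in strips $j\pm1$ are each at most $CD^{1/2}\tau_j^{1/3}$ in absolute value. By (b), the new weight in strip $j$ is at least $D\tau_j^{1/3}$. This gives \eqref{eq:low}.

\medskip
\noindent\textbf{Scales at which the walls are low.}
Let $h_i^\circ$ be the profile obtained by turning off the switches in $\cP_1$ and leaving the others in their actual states. Condition on all the $\sS_k^\pm$, on which switches are active, and on $(\sigma_k)_{k\notin\cP_1}$. Then $h_i=h_i^\circ$ with probability at least $2^{-J}$. So the law of $h_i^\circ$ is at most $2^J$ times that of $h_i$.

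For a function $h$, let $\theta_k(h)$ be its oscillation on $[R_{k+1},R_k]\cap[0,\ell]$ divided by $\sqrt{R_k}$, where $0\le k\le J$ and $R_{J+1}:=0$. Let $\cP_2$ be the set of $j\in\cP_1$ that are $D^{1/8}$-tame both for $(\theta_k(h_1^\circ))_k$ and for $(\theta_k(h_2^\circ))_k$. The variables $\theta_k(B)$ are independent and have uniform Gaussian tails. Lemmas~\ref{lem:count} and~\ref{lem:compare}, together with \eqref{eq:P1} and $|\mathcal J|\ge J/(2b)-1$, give
\begin{equation}\label{eq:P2}
\P\bigl(|\cP_2|<J/(4b)\bigr)\le C'2^J2^{-100(1-\alpha)J}\le C'K^{-10}.
\end{equation}

Let $j\in\cP_2$. Summing the oscillations, $|h_i^\circ(y)|\le CD^{1/8}1.01^{|k-j|}\sqrt{R_k}$ for $y\in[R_{k+1},R_k]\cap[0,\ell]$. Since $\sqrt{R_k/R_j}=2^{(j-k)/3}$,
\begin{equation}\label{eq:majorant}
|h_i^\circ(y)|\le CD^{1/8}\sqrt{R_j}\,(1+y/R_j),\qquad0\le y\le\ell .
\end{equation}

\medskip
\noindent\textbf{Effect of one switch on $F$.}
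Fix $j\in\cP_2$ and arbitrary states of the other switches of $\cP_1$. By \eqref{eq:off} and \eqref{eq:up}, $h_i^-$ equals $h_i^\circ$ except on the intervals $I_k$ with $k\in\cP_1\setminus\{j\}$. On such an interval, $h_i^-\le h_i^\circ+2a\sqrt{R_k}$. Since $|k-j|\ge b$ and $4a2^{-b/3}\le1$, we have $2a\sqrt{R_k}\le\sqrt{R_j}(1+y/R_j)$ for $y\in I_k$. Set
\[
\psi_i^\pm(y):=\frac{h_i^\pm(R_jy)-\eta}{\sqrt{R_j}},\qquad0\le y\le\ell/R_j .
\]
Recall that $a=D^{1/4}$ and $\eta\le\sqrt{R_j}$. For large $D$, the bounds \eqref{eq:up}, \eqref{eq:low} and \eqref{eq:majorant} yield
\[
\psi_i^-(y)\le\eps a(1+y),\qquad\psi_1^+(1)\ge(1-4\eps)a,\qquad\psi_2^+\le(\kappa_2+5\eps)a\ \text{ on }I .
\]
The two halves of $B$ are independent, and the switch does not change the walls on $[-\ell,0]$. By Brownian scaling and Lemma~\ref{lem:spike},
\begin{equation}\label{eq:ratios}
F(h_1^+)\le q_1F(h_1^-),\qquad F(h_2^+)\ge q_2F(h_2^-).
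\end{equation}

\medskip
\noindent\textbf{Conclusion.}
Reveal the sheets $\sS_k^\pm$ and which switches are active; this determines $\cP_1$. Next reveal $(\sigma_k)_{k\notin\cP_1}$, which determines $\cP_2$, and then $(\sigma_k)_{k\in\cP_1\setminus\cP_2}$. Let $\mathcal H$ be the resulting $\sigma$-field. Given $\mathcal H$, the variables $(\sigma_j)_{j\in\cP_2}$ are independent Bernoulli$(p)$. By \eqref{eq:ratios} and Lemma~\ref{lem:cube},
\[
\E[F(h_1)F(h_2)\mid\mathcal H]\le2e^{-\gamma|\cP_2|}\,\E[F(h_1)^2\mid\mathcal H]^{1/2}\,\E[F(h_2)^2\mid\mathcal H]^{1/2}.
\]
Take expectations, and use \eqref{eq:P2} and the Cauchy--Schwarz inequality. This proves the proposition with $c_*=\min(1,\gamma/(8b))$, which depends only on $\lambda$.
\end{proof}

\section{Proof of Theorems~\ref{thm:energy} and~\ref{thm:paths}}

We use the following consequence of \cite{Wu,DZ}, and recall its short proof.

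\begin{lemma}\label{lem:onepath}
Let $X$ be the polymer from $(0,0)$ to $(0,T)$. Then $(H_{\beta,T},X(T\,\cdot)/\rho_{\beta,T})$ converges in law to $(\cL,\pi)$, where $\pi$ is the geodesic of $\cL$ from $(0,0)$ to $(0,1)$.
\end{lemma}

\begin{proof}
The pair is tight by \eqref{eq:wu} and \cite{DZ}. Let $(\cL,\tilde\pi)$ be a limit point, and fix $t\in(0,1)$. Given $\xi$, the rescaled position at time $t$ has density proportional to $\exp(\chi_{\beta,T}\Phi_T)$, where $\Phi_T(x)=H_{\beta,T}(0,0;x,t)+H_{\beta,T}(x,t;0,1)$. The functions $\Phi_T$ are tight and $\chi_{\beta,T}\to\infty$. So, for all $M,\delta>0$, the mass of $\{|x|<M:\Phi_T(x)<\max_{[-M,M]}\Phi_T-\delta\}$ tends to zero in probability. Hence $\tilde\pi(t)$ maximises $\cL(0,0;\cdot,t)+\cL(\cdot,t;0,1)$, and $\tilde\pi(t)=\pi(t)$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Assume that $\lambda:=\beta_2/\beta_1<1$, and set
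\[
L_1^T:=H_{\beta_1,T},\qquad L_2^T(x,s;y,t):=\lambda^{1/3}H_{\beta_2,T}(\lambda^{-2/3}x,s;\lambda^{-2/3}y,t).
\]
Since $\rho_{\beta_2,T}=\lambda^{2/3}\rho_{\beta_1,T}$, the point $(x,s)$ stands for $(\rho_{\beta_1,T}x,Ts)$ in both fields. Let $\xi^T$ be the noise in these coordinates. By \eqref{eq:wu} and \eqref{eq:speed}, the two fields converge to landscapes of speeds $1$ and $\lambda$. We check the other hypotheses of Theorem~\ref{thm:general}.

\medskip
\noindent\textbf{Association.}
Condition on the integrals $\xi(\Lambda_k)$ over finitely many disjoint rectangles. By the chaos expansion, the conditional expectation of $Z_\beta(u)$ is the heat kernel times a Brownian bridge average of
\[
\prod_k\exp\Bigl(\frac{\beta o_k\,\xi(\Lambda_k)}{|\Lambda_k|}-\frac{\beta^2o_k^2}{2|\Lambda_k|}\Bigr),
\]
where $o_k\ge0$ is the time that the bridge spends in $\Lambda_k$. This is increasing in the independent variables $\xi(\Lambda_k)$, and it converges to $Z_\beta(u)$ in $L^2$ as the rectangles refine and exhaust the plane. Association follows from Harris's inequality.

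\medskip
\noindent\textbf{Locality.}
Fix $u=(x,s;y,t)$ and $w>0$. Let $\mathsf q$ be the quenched probability that the polymer corresponding to $L_i^T(u)$ stays, after rescaling, in $(x\wedge y-w,x\vee y+w)$. The product of $\mathsf q$ and the partition function is given by the chaos expansion with the heat kernel killed outside this interval. It therefore depends only on the noise in the required box. Let $Y^T$ be the free energy defined with this product. If $\mathsf q\ge1/2$, then $|L_i^T(u)-Y^T|\le\chi_{\beta_i,T}^{-1}\log2$, which tends to zero.

By Markov's inequality, $\P(\mathsf q<1/2)$ is at most twice the annealed probability that the polymer deviates by $w$ from the segment joining its endpoints. By translation and shear invariance \cite{AKQ,AJRS} and Lemma~\ref{lem:onepath}, its upper limit is at most $2\P(\max|\pi|\ge w(t-s)^{-2/3})$. This decays faster than any power, by Lemma~\ref{lem:dov}(iv).

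Theorem~\ref{thm:general} now applies along any sequence $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Consider a joint limit point of the two free energies and the two rescaled paths. By Theorem~\ref{thm:energy} the landscapes are independent. By Lemma~\ref{lem:onepath} the paths are their geodesics $\pi,\pi'$, which are therefore independent too. For $t\in(0,1)$, the law of $\pi(t)$ has no atoms, by Lemma~\ref{lem:dauvergne} and because a fixed point is almost surely not a local maximum of Brownian motion. Hence $\beta_1^{2/3}\pi(t)\ne\beta_2^{2/3}\pi'(t)$ almost surely. The last claim follows from the portmanteau theorem and bounded convergence.
\end{proof}

\section{Landscape estimates and toolbox}\label{sec:tools}

Here we state the results from the literature that the proofs use. Let $L$ be a directed landscape of speed $\lambda\le1$, and write
\[
\bar L(x,s;y,t):=L(x,s;y,t)+\frac{(x-y)^2}{\lambda(t-s)} .
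\]
The first lemma gathers results from Sections 10, 12 and 13 of \cite{DOV}, transferred to speed $\lambda$ by \eqref{eq:speed}. Parts (ii), (iii) and the estimate in (iv) are weakened forms of Corollary~10.7, Proposition~10.5 and Proposition~12.3 there.

\begin{lemma}[\cite{DOV}]\label{lem:dov}
\leavevmode
\begin{enumerate}
\item[(i)] $L$ is continuous, has independent increments, and satisfies the metric composition law $L(x,r;y,t)=\max_v\bigl(L(x,r;v,s)+L(v,s;y,t)\bigr)$ for $r<s<t$. Its law is invariant under \eqref{eq:rescale} and under $L\mapsto L(-y,-t;-x,-s)$. The field $\bar L(\cdot,0;\cdot,1)$ is stationary on $\R^2$.
\item[(ii)] There is $\Xi\ge1$ with $\P(\Xi>m)\le Ce^{-cm^{3/2}}$ such that, for all $x,y\in\R$ and $0\le s<t\le1$,
\[
|\bar L(x,s;y,t)|\le\Xi\,(t-s)^{1/3}\log^2\frac{2+|x|+|y|}{t-s}.
\]
\item[(iii)] The $\frac13$-H\"older constant of $\bar L(\cdot,0;\cdot,1)$ on a unit square exceeds $m$ with probability at most $Ce^{-cm^{3/2}}$.
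\item[(iv)] Almost surely, any two points at distinct times are joined by a continuous geodesic. For fixed endpoints at times $0$ and $1$, the geodesic $\pi$ is almost surely unique and
\[
|\pi(t)-\pi(s)|\le\Theta\,|t-s|^{2/3}\log\frac2{|t-s|},
\]
where $\Theta$ has finite moments of all orders.
\end{enumerate}
\end{lemma}

The variable $\cL(0,0;0,1)$ has the GUE Tracy--Widom law. We need the exact constant in its upper tail \cite{RRV}:
\begin{equation}\label{eq:tw}
\P\bigl(\bar L(x,0;y,1)\ge\lambda^{1/3}m\bigr)=\exp\bigl(-(\tfrac43+o(1))m^{3/2}\bigr),\qquad m\to\infty .
\end{equation}

Part (ii) confines all geodesics across a strip simultaneously.

\begin{lemma}\label{lem:confine}
If $(v,t)$ lies on a geodesic from $(x,0)$ to $(y,1)$, then the distance from $v$ to $[x\wedge y,x\vee y]$ is at most $C\,\Xi\log^2(2+|v|)$.
\end{lemma}

\begin{proof}
Let $d\le d'$ be the distances from $v$ to the points $x$ and $y$. We may assume that $v$ lies outside the interval and that $d\ge1$. Then
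\[
\frac{(v-x)^2}t+\frac{(v-y)^2}{1-t}-(x-y)^2\ge(d+d')^2-(d'-d)^2=4dd'.
\]
Since $L$ is additive along the geodesic, Lemma~\ref{lem:dov}(ii) gives
\[
dd'\le C\,\Xi\log^2(2+2|v|+2d')\le C\,\Xi\,d'\log^2(2+|v|).\qedhere
\]
\end{proof}

\begin{lemma}[Dauvergne \cite{Dauvergne}]\label{lem:dauvergne}
On $[-1,1]$, the law of $y\mapsto\cL(0,0;y,1)-\cL(0,0;0,1)$ has a bounded density with respect to the law of $B$.
\end{lemma}

The next estimate is the source of the exponent $1/3$ in Theorem~\ref{thm:sep}.

\begin{lemma}\label{lem:wedge}
Let $B_0,B_1,B_2$ be independent copies of $B$. For $\eta,\ell>0$,
\[
\P\bigl(B_1\ge B_0-\eta\text{ and }B_2\ge B_0-\eta\text{ on }[-\ell,\ell]\bigr)\le C(\eta^2/\ell)^{3/2}.
\]
\end{lemma}

\begin{proof}
The processes $B_1-B_0$ and $B_2-B_0$ have correlation $1/2$. After a linear change of coordinates, the event on $[0,\ell]$ says that a planar Brownian motion stays in a wedge of angle $\vartheta=2\pi/3$, starting at distance $O(\eta)$ from the apex. This has probability at most $C(\eta/\sqrt\ell)^{\pi/\vartheta}$ \cite{Spitzer,BS}. The event on $[-\ell,0]$ is an independent copy.
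\end{proof}

The last fact is the usual monotonicity of Brownian motion above a wall. It follows from Holley's inequality on a finite mesh; compare Lemmas~2.6 and~2.7 of \cite{CH}.

\begin{lemma}\label{lem:mono}
Consider a Brownian motion on a compact time interval, conditioned to stay above an upper semicontinuous function with values in $[-\infty,\infty)$, and started strictly above it. Its law is stochastically increasing in this function and in the starting point.
\end{lemma}

\section{Proof of intermediate lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:restricted}]
Round $x$ and $y$ down to $16^{-k}\Z$. Let $M_k(U')$ be the largest sum of $2^k$ consecutive increments $L_i(u)$, $u\in\mathcal D_k(U')$, joining the rounded points. Set $L_i^U(x,y)=\sup_{U'}\limsup_kM_k(U')$, which is $\cF_U$-measurable. The upper bound follows from metric composition and continuity.

Suppose that a geodesic stays in $U$, and hence in the interior of some $U'$. Round its positions at the $2^k+1$ subdivision times. Apply Lemma~\ref{lem:dov}(iii) at time scale $2^{-k}$. There are $O(2^{7k/3})$ relevant unit squares, so almost surely all their H\"older constants are at most $k$ for large $k$. Rounding then changes each increment by $O(k2^{-4k/3})$, including the parabolic term. The total change tends to zero, which gives equality.
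\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bkr}]
Association is preserved by convergence in law, which gives (i). Definition~\ref{def:local} with $w\to\infty$ gives (ii).

Let $A\in\cF_U$ and $\delta>0$. Up to an error of probability $\delta$, the event $A$ belongs to the tail $\sigma$-field of one compact interval $U'\subset U$. Let $w>0$ be smaller than the distance from $U'$ to the complement of $U$. Since $|\mathcal D_k(U')|=O(2^{9k})$, we can choose $n$ with
\[
\sum_{k\ge n}2|\mathcal D_k(U')|\,\varphi\bigl(w(2^{-k}(t-s))^{-2/3}\bigr)<\delta .
\]
Up to a further error $\delta$, the event $A$ says that a finite vector of variables $L_i(u)$, $u\in\bigcup_{k\ge n}\mathcal D_k(U')$, lies in a Borel set whose boundary has probability zero. Replace these variables by the corresponding $Y^N$. This gives an event $A^N$ determined by $\xi^N$ on $U\times[s,t]$. In the limit, it differs from the same event for the $L_i^N(u)$ with probability at most $\delta$.

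It follows that the joint law of finitely many events $A\in\cF_U$ is a limit of joint laws of events determined by a white noise on the corresponding boxes $U\times[s,t]$. It therefore suffices to prove (iii) and (iv) for such events, and (iii) is then clear.

For (iv), the endpoints of the $U_k$ cut the strip into finitely many cells that carry independent noises. By a further approximation, we may assume that each cell takes finitely many values. If $U_k\cap U_l=\emptyset$, then on $A_k\cap E_l$ the cells of $U_k$ certify $\bigcup A_k$, and the disjoint set of cells of $U_l$ certifies $\bigcup E_l$. The claim is now an instance of the BKR inequality \cite{BK,Reimer}, which says that on a finite product space two events occur disjointly with probability at most the product of their probabilities.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
By Lemma~\ref{lem:dov}(i), $h_i$ has the law of $y\mapsto\cL(0,0;y,\lambda_is)-\cL(0,0;0,\lambda_is)+\mu y$, with $|\mu|\le C'K^{2\alpha}$. For large $K$ we have $\ell\le(\lambda_is)^{2/3}$ and $\mu^2\ell\le1$. By Lemma~\ref{lem:dauvergne} and scaling, the law of $h_i$ is at most a constant times that of $B(y)+\mu y$. The Girsanov density of the latter is bounded in $L^{1/\alpha}$, and H\"older's inequality gives the claim. The case of $g_i$ follows by time reversal.
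\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
The points $(1\pm\eps/2)R$ cut $\R$ into three open intervals $U_-,U_0,U_+$. In the strip $\R\times[0,1]$, consider the event
\[
G:=\{L_1^{U_0}(R,R)\ge D\}\in\cF_{U_0}.
\]
Let $E$ be the event that $\Xi\le D^{11/10}$ for both landscapes, so that $\P(E^c)\le Ce^{-cD^{33/20}}$. On $E$, for large $D$, Lemma~\ref{lem:confine} has three consequences. Geodesics with both ends at most $(1-\eps)R$ stay in $U_-$. Those with both ends at least $(1+\eps)R$ stay in $U_+$. Those from $(R,0)$ to $(R,1)$ stay in $U_0$. By Lemma~\ref{lem:restricted} and \eqref{eq:tw},
\begin{equation}\label{eq:PG}
\P(G)=\exp\bigl(-(\tfrac43+o(1))D^{3/2}\bigr).
\end{equation}

Let $E'$ be the event that $\bar L_i(x,0;y,1)\le(\kappa_i+\eps)D$ for $i=1,2$ and $|x|,|y|\le2R$. Take a grid of mesh $D^{-3}$. By Lemma~\ref{lem:dov}(iii), outside an event of probability $CR^2e^{-cD^{33/20}}$, every value is within $2D^{1/10}$ of a value on the grid. Since $(\kappa_i+\eps)/\kappa_i\ge1+\eps$, a union bound and \eqref{eq:tw} give
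\[
\P(E'^c)\le\exp\bigl(-(\tfrac43+o(1))(1+\eps)^{3/2}D^{3/2}\bigr).
\]
Comparing with \eqref{eq:PG}, for large $D$,
\begin{equation}\label{eq:good}
\P(E^c)+\P(E^c\cup E'^c\mid G)\le e^{-D}.
\end{equation}

By Lemma~\ref{lem:bkr}(iii), the countable family $\{L_i^{U_\pm}(x,y):x,y\in\mathbb Q\cap U_\pm\}$ is independent of $G$. We can therefore couple a sample of $\P$ with a sample of $\P(\cdot\mid G)$ so that this family is the same in both. Suppose that the first sample is in $E$ and the second is in $E\cap E'$. Their sheets then satisfy (a), by Lemma~\ref{lem:restricted} and continuity, and they satisfy (b)--(d) by construction. Let $\nu$ be $1-e^{-D}$ times the joint law of the two pairs of sheets, restricted to this event. By \eqref{eq:good}, $\nu$ has mass at least $1-2e^{-D}$.

Set $p:=e^{-D}\P(G)$. This does not depend on the admissible pair, since $G$ involves only $L_1$. The marginals of $\nu$ satisfy $\nu^-\le(1-e^{-D})P$ and $p\nu^+\le e^{-D}P$. Hence $\nu':=P-(1-p)\nu^--p\nu^+$ is a non-negative measure, whose mass is one minus that of $\nu$. Sample $(\sS^-,\sS^+)$ from the sum of $\nu$ and the image of $\nu'$ on the diagonal, and call the switch active in the first case.
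\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Write $\zeta_k=\zeta(\sS_k)$, $e_k=|x_k-y|/r_k$ and $Y_k=\log^2(e+|y|/r_k)$, with $e_{J+1}=0$. For large $K$ we have $e_0\le K^{2\alpha}$. For $1\le k\le J$, let $e_k^*=\max(e_{k-1},e_k,e_{k+1})$, and let $\bar x_k$ be the linear interpolation in time between $x_{k-1}$ and $x_{k+1}$. Thus $\bar x_k=\frac13x_{k-1}+\frac23x_{k+1}$ for $k<J$, and $\bar x_J=\frac12(x_{J-1}+y)$. Since
\[
\tfrac13\,2^{2/3}+\tfrac23\,2^{-2/3}<0.95\qquad\text{and}\qquad\tfrac12\,2^{2/3}<0.95,
\]
we have $|\bar x_k-y|\le0.95\,e_k^*r_k$.

Replacing $x_k$ by $\bar x_k$ increases the sum of the parabolic terms in \eqref{eq:chain} by at least $(x_k-\bar x_k)^2/\tau_k$. By optimality, the roughness terms must make up for this. Therefore
\[
(x_k-\bar x_k)^2/r_k^2\le C(\zeta_{k-1}+\zeta_k)Y_k(1+e_k^*).
\]
By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:contract}
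e_k\le0.96\,e_k^*+C(\zeta_{k-1}+\zeta_k)Y_k .
\end{equation}

Fix $m\le J$ with $j-1\le m\le j+2$, and let $k\in\{0,\dots,J\}$ maximise $e_k\,0.98^{|k-m|}$. If $k=0$, then $e_m\le K^{2\alpha}0.98^{J/2-1}\le1$ for large $K$, because $\alpha\le10^{-3}$. If $k\ge1$, then $e_k^*\le e_k/0.98$, and \eqref{eq:contract} gives
\[
e_m\le e_k\,0.98^{|k-m|}\le C(\zeta_{k-1}+\zeta_k)Y_k\,0.98^{|k-m|}.
\]
Now $Y_k\le C(1+|k-j|)^2Y_j$ and $1.01\cdot0.98<1$. Since $j$ is $A$-tame, $e_m\le CAY_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
The variable $\zeta_k$ violates the tameness condition for at most
\[
N_k:=(1+202\log\zeta_k)\mathbf 1\{\zeta_k>D^{1/8}\}
\]
indices $j$. Since $b=\lceil\log^2D\rceil$, the tail bound gives $\E[2^{4000bN_k}]\le2$ for large $D$. By independence and Markov's inequality, $\P(\sum_kN_k>J/(20b))\le2^{J+1}2^{-200J}\le2^{-100J}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spike}]
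Let $\nu$ be the law of $B$ conditioned to stay above $\psi^-$ on $[0,\ell']\setminus I$. Then
\[
Q=\frac{\nu(B\ge\psi^+\text{ on }I)}{\nu(B\ge\psi^-\text{ on }I)} .
\]
By Lemma~\ref{lem:mono}, $\nu$ dominates the unconditioned law. Hence
\[
\nu(B\ge v\text{ on }I)\ge\Psi(v):=\P(B\ge v\text{ on }I)=\exp\Bigl(-\frac{(1+o(1))v^2}{4(1-2\eps)}\Bigr),\qquad v\to\infty .
\]
This proves the second claim with $q_2:=\Psi((\kappa_2+5\eps)a)$. It also shows that the denominator of $Q$ is at least $\Psi(3\eps a)$.

By Lemma~\ref{lem:mono} again, $\nu$ is dominated by the law of a Brownian motion $B'$ of variance $2$, started from $2\eps a$ and conditioned to stay above $\eps a(1+y)$ on $[0,\ell']$. Let $X(y)=B'(y)-\eps a(1+y)$. By Girsanov's theorem, the law of $X$ is that of a three-dimensional Bessel process of variance $2$, started from $\eps a$ and reweighted by $e^{-\eps aX(\ell')/2}/X(\ell')$. The conditional mean of this weight given $X(1)$ is decreasing in $X(1)$. So $B'(1)$ is stochastically dominated by $3\eps a+\sqrt2\,|N|$, where $N$ is a standard Gaussian vector in $\R^3$. This proves the first claim with
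\[
q_1:=\frac{\P\bigl(\sqrt2\,|N|\ge(1-7\eps)a\bigr)}{\Psi(3\eps a)}=\exp\Bigl(-\frac{a^2}4\Bigl((1-7\eps)^2-\frac{9\eps^2}{1-2\eps}+o(1)\Bigr)\Bigr).
\]
By \eqref{eq:eps}, $q_1<q_2$ when $a$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cube}]
Let $Q_i$ be the probability measure with density $f_i^2/\|f_i\|_2^2$, and set $p_i=pq_i^2/(1-p+pq_i^2)$, so that $p_1<p_2$. Given all other coordinates, a coordinate equals $1$ with probability at most $p_1$ under $Q_1$, and at least $p_2$ under $Q_2$. Let $A$ be the event that the number of ones is at least $n(p_1+p_2)/2$. By stochastic domination and Hoeffding's inequality, $Q_1(A)$ and $Q_2(A^c)$ are both at most $e^{-n(p_2-p_1)^2/2}$. The Cauchy--Schwarz inequality on $A$ and on $A^c$ gives
\[
\E[f_1f_2]\le\bigl(Q_1(A)^{1/2}+Q_2(A^c)^{1/2}\bigr)\|f_1\|_2\|f_2\|_2 .\qedhere
\]
\end{proof}

\section{Discussion and related works}

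\noindent\textbf{Chaos in temperature and in disorder.}
The closest earlier work is \cite{GGH}. It also exploits the fact that the transversal scale depends on the temperature. When the ratio of the temperatures diverges, one polymer lives in a region that is very thin on the scale of the other. For a fixed ratio both polymers explore comparable regions, and the mismatch only yields a small gain at each scale. Proposition~\ref{prop:walls} accumulates these gains over the scales. For temperature chaos in mean-field spin glasses, see Panchenko \cite{Panchenko}.

Disorder chaos, in which part of the noise is refreshed, has been studied more. We refer to Chatterjee \cite{Chatterjee} and, for last-passage percolation, to \cite{GH,ADS,AHT,Bhatia}. A change of temperature introduces no new randomness, so the noise semigroup used in that theory is not available here.

\medskip
\noindent\textbf{Origin of the ingredients.}
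Lemma~\ref{lem:bkr}(iv), the inequality \eqref{eq:negcor} and the two-step plan are adapted from \cite{Flath}. The identity \eqref{eq:bilinear}, with a common past and two independent futures, is a discrete form of the Clark--Ocone formula, which Gu and Komorowski \cite{GK} used for the KPZ equation. The influence of thin time strips on the directed landscape was studied by Himwich and Parekh \cite{HP}. The function $F$ is the probability that a Brownian motion stays above a quenched wall, a quantity analysed by Mallein and Mi\l o\'s \cite{MM}. Lemma~\ref{lem:cube} is a standard bound on a Hellinger affinity.

\medskip
\noindent\textbf{Scope of the criterion.}
Theorem~\ref{thm:general} is false for equal speeds, as $L_1=L_2$ shows. It is also false without locality, since \eqref{eq:speed} builds a landscape of any speed from $\cL$ by a spatial dilation. Independent lattice weights can be written as increasing functions of a white noise. For a lattice polymer, the theorem thus reduces chaos between two temperatures to statements about each temperature separately: convergence to the directed landscape, locality, and a difference between the two transversal constants.

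\medskip
\noindent\textbf{Temperatures that merge.}
By a diagonal argument, Theorems~\ref{thm:energy} and~\ref{thm:paths} remain true if $\beta_1$ is fixed and $\beta_2-\beta_1\to0$ slowly enough. The argument of Fisher and Huse \cite{FH} predicts chaos as soon as $|\beta_2-\beta_1|\gg T^{-1/6}$. We do not prove this, since our constant $c_*$ degenerates as $\lambda\to1$.

\end{document}
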